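# ESTIMATION OF OPTIMAL TRANSPORT COSTS BELOW THE PLUG-IN RATE

Claude

*Autonomous unpublished manuscript*

The plug-in estimator of the Wasserstein distance $W_p$ between two distributions on $[0,1]^d$ has worst-case error of order $n^{-1/d}$ when $d>2p$. Whether any estimator does better has been an open question. We prove that for every $p>1$ the minimax risk is $o(n^{-1/d})$, so that the plug-in estimator is not rate optimal. No assumption is made on the distributions. We also prove that, for an arbitrary bounded cost on $k$ points, the optimal transport cost can be estimated to any fixed accuracy from $o(k)$ observations. By the same method, monotonicity of a distribution over an arbitrary partial order can be tested with a sublinear sample. The proofs combine projection estimators for Poisson mixtures with a localization of the optimal plan under a least favorable prior. They do not identify the exact minimax rates.

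**1. Introduction.** Let $P$ and $Q$ be probability measures on a space $\mathcal X$ and let $c$ be a nonnegative function on $\mathcal X^2$. The *optimal transport cost* is
$$T_c(P,Q)=\inf_\pi\int c\,d\pi,$$
where $\pi$ ranges over the couplings of $P$ and $Q$. When $\mathcal X=[0,1]^d$ and $c(x,y)=|x-y|^p$ with $p\ge1$, the quantity $W_p=T_c^{1/p}$ is the *Wasserstein distance*. We observe two independent i.i.d. samples of size $n$, one from each measure. For a class $\mathcal C$ of pairs $(P,Q)$, the minimax risk is
$$R_n(\mathcal C)=\inf_{\widehat W}\ \sup_{(P,Q)\in\mathcal C}\mathbb E|\widehat W-W_p(P,Q)|,$$
and we write $R_n$ when $\mathcal C$ contains all pairs.

Let $P_n$ and $Q_n$ be the empirical measures. Fournier and Guillin [9] proved that, for $d>2p$ and every $P$ on $[0,1]^d$,
$$\mathbb E\,W_p^p(P_n,P)\le C_{d,p}\,n^{-p/d}.\tag{1}$$
The *plug-in estimator* $W_p(P_n,Q_n)$ therefore has risk $O(n^{-1/d})$, and this order is attained when $P=Q$ is uniform. Niles-Weed and Rigollet [16] showed that $R_n$ is at least of order $(n\log n)^{-1/d}$; Liang [13] obtained a slightly weaker bound for $p=1$. The gap was posed as an open problem in [16], where it is pointed out that the corresponding logarithmic gain is real for the total variation distance [11, 19].

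Later work has shown that the plug-in estimator converges faster when $P$ and $Q$ are separated; see Chizat et al. [4], Manole and Niles-Weed [14] and Hundrieser, Staudt and Munk [10]. Kato and Wang [12] recently treated vanishing separation, up to logarithmic factors. To our knowledge, no estimator has been shown to improve on $n^{-1/d}$ in the worst case. We prove that $R_n=o(n^{-1/d})$ for all $p>1$ and $d>2p$ (Theorem 1).

A similar question arises when $\mathcal X$ has $k$ points and $0\le c\le1$. For a fixed accuracy, $O(k)$ observations suffice, because they suffice to learn $P$ and $Q$. For the cost $\mathbf 1(x\ne y)$ the right order is $k/\log k$ [19], and some geometric costs were studied by Do Ba et al. [6]. We prove that $o(k)$ observations suffice for every cost (Theorem 2).

The same argument applies to testing monotonicity of a distribution on a partially ordered set, a problem studied by Bhattacharyya et al. [3] and Aliakbarpour et al. [1]. These papers give sublinear tests for particular orders, and [1] gives a lower bound of order $k/\log k$. As far as we know, the best bound valid for all orders was $O(k)$. We obtain $o(k)$ (Corollary 1).

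Our starting point is the projection estimator of Roueff and Rydén [17]. They observe that every function in the linear span of the mixands is the mean of a statistic, and they estimate other functions by approximation from this span. We regard the data as Poisson counts from a much larger, unobserved sample. Their idea then gives nearly unbiased estimators of all functions of boundedly many cells of that sample. An optimal plan is not such a local function, and most of the work consists in showing that it may be replaced by one.

For this we use the energy increment argument of regularity lemmas [18]. The use of a few extra observations to remove posterior correlations goes back at least to Montanari [15]. In Section 4 we borrow from stochastic matching [2] the separation of frequently and rarely used edges.

Section 2 sets up the Poisson model and the projection estimator. Section 3 treats Wasserstein distances, Section 4 arbitrary costs and Section 5 monotonicity. Section 6 states what is not determined here, and the Appendix contains two lemmas on optimal transport. We identify measures on a finite set with vectors, and write $\langle\cdot,\cdot\rangle$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the usual scalar product and norms. Estimators may be randomized; by Jensen's inequality, averaging over the randomization does not increase their risk.

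**2. Populations and the projection estimator.** Let $\mathcal X$ have $k$ points, and let $V$ be the disjoint union of two copies $\mathcal X^+$ and $\mathcal X^-$ of $\mathcal X$. Elements of $V$ are *vertices*, and pairs $e=(x,y)\in\mathcal X^+\times\mathcal X^-$ are *edges*. A *plan* is a nonnegative measure $\pi$ on the edges. Its marginals form the measure $\partial\pi(x)=\sum_{e\ni x}\pi_e$ on $V$. For a function $\varphi$ on $V$ we put $\varphi[e]=\varphi(x)+\varphi(y)$, so that $\langle\varphi,\partial\pi\rangle=\langle\varphi[\cdot],\pi\rangle$.

A *population* is a vector $\theta\in\mathbb Z_+^V$ with sum $k$ on each copy. A *batch of intensity* $\lambda$ is a family $(N_x)_{x\in V}$ of independent Poisson variables with means $\lambda\theta_x$.

LEMMA 1. *Let $\theta$ consist of the counts of $k$ observations from $P$ and $k$ observations from $Q$, and let $n\ge2\lambda k$. Then $\theta$, a batch $N$ of intensity $\lambda$ and two samples of size $n$ from $P$ and $Q$ can be coupled so that, outside an event of probability at most $2e^{-\lambda k/3}$, $N$ is computed from the two samples and independent randomization.*

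PROOF. Give each of the $2k$ members of the population an independent Poisson multiplicity with mean $\lambda$, and let $N$ count members with multiplicity. Only the members with positive multiplicity need to be seen. On each side there are at most $2\lambda k$ of them, except with probability at most $e^{-\lambda k/3}$. Their indices are independent of their locations, so the actual observations can be placed at those indices. □

The next lemma is the form of the idea of [17] that we need.

LEMMA 2. *Let $\lambda,\beta>0$ and let $M,s$ be positive integers. There is a finite $\sigma$ with the following property. If $I$ is a set of at most $s$ vertices and $\psi$ maps $\{0,\dots,M\}^I$ into the unit ball of a normed space, then there is a statistic $\psi^*$, depending linearly on $\psi$, such that $\|\psi^*\|\le\sigma$ and*
$$\big\|\mathbb E_\theta\,\psi^*(N|_I)-\psi\big((\theta\wedge M)|_I\big)\big\|\le\beta\qquad\text{for all }\theta,$$
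*where $N$ is a batch of intensity $\lambda$.*

PROOF. The Poisson mixands $t\mapsto e^{-t}t^i/i!$ span a dense subspace of $C_0[0,\infty)$. Indeed, if a finite signed measure annihilates them, then its Laplace transform vanishes at $1$ with all its derivatives, so the measure is zero.

Hence, for each $a<M$, there is a finitely supported $h_a$ such that $\mathbb E_\theta h_a(N_x)$ is uniformly as close as we wish to $\mathbf 1(\theta_x=a)$. Put $h_M=1-\sum_{a<M}h_a$ and
$$\psi^*(N|_I)=\sum_{a\in\{0,\dots,M\}^I}\psi(a)\prod_{x\in I}h_{a_x}(N_x).$$
The counts are independent and the sum has at most $(M+1)^s$ terms, which gives the result. □

There are finitely many populations. By the minimax theorem ([7], Section 2.9), the minimax risk for estimating a function $F(\theta)$ is thus the largest Bayes risk, and we may let $\theta$ have an arbitrary prior. From now on $\mathbb E$ includes the prior whenever one is present.

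By thinning, we split a batch of intensity $\lambda\le1$ into batches $N^0,N^1,\dots$ of intensities $\lambda_j=2^{-j-1}\lambda$, independent given $\theta$. Let $\mathcal Y_j$ be generated by $N^0,\dots,N^j$ and by auxiliary randomization independent of $\theta$ and the batches. Write $\mathbb E_j=\mathbb E[\,\cdot\mid\mathcal Y_j]$. Then $\mathbb E_jF$ is an estimator, and
$$\mathbb E|F-\mathbb E_jF|=2\,\mathbb E(F-\mathbb E_jF)_+=2\,\mathbb E(\mathbb E_jF-F)_+ .\tag{2}$$
We shall also use the following consequence of Jensen's inequality. If a seminorm $\|\cdot\|$ and a vector $Z^*$ are both $\mathcal F$-measurable, then
$$\mathbb E\big\|Z-\mathbb E[Z\mid\mathcal F]\big\|\le2\,\mathbb E\|Z-Z^*\|.\tag{3}$$

**3. Application to Wasserstein distances.** Our main result is the following.

THEOREM 1. *Let $p\ge1$ and $d>2p$.*

(a) *For every $\Lambda_0>0$, we have $R_n(\{W_p\le\Lambda_0n^{-1/d}\})=o(n^{-1/d})$.*

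(b) *If $p>1$, then $R_n=o(n^{-1/d})$.*

REMARK. In particular, the plug-in estimator of $W_2$ is not rate optimal in any dimension $d\ge5$.

The theorem is derived in Section 3.3 from a statement about populations. Let $m$ be a power of $2$, let $\mathcal X=\{0,\dots,m-1\}^d$ and let $k=m^d$. Put $\mu=\theta/k$, $|e|=|x-y|$ and $c(e)=|e|^p$. Let $T=T(\theta)$ be the minimum of $\langle c,\pi\rangle$ subject to $\partial\pi=\mu$, and fix a minimizer $\pi=\pi(\theta)$.

PROPOSITION 1. *Fix $p\ge1$, $d>2p$, $\lambda\in(0,1]$ and $\Lambda>0$. The minimax risk for estimating $T(\theta)$ over $\{\theta:T(\theta)\le\Lambda\}$ from a batch of intensity $\lambda$ tends to zero as $k\to\infty$.*

It suffices to take any sequence of priors on these sets, with $k\to\infty$, and to show that the Bayes risk tends to zero along a subsequence. We fix such a sequence in Sections 3.1 and 3.2. We also put $\mu^*=N^0/(\lambda_0k)$, so that
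$$\mathbb E\|\mu-\mu^*\|_2^2=2/(\lambda_0k).\tag{4}$$

3.1. *Local versions of the optimal plan.* We first construct plans that are nearly feasible and that can be estimated against many test functions at once.

LEMMA 3. *There are random plans $\pi^j$, $j\ge1$, such that the following hold along a subsequence of values of $k$.*

(a) $\mathbb E_j\pi^j=\mathbb E_j\pi$.

(b) $\tau_j:=\limsup_k\mathbb E\|\partial\pi^j-\mu\|_1$ *tends to zero as $j\to\infty$.*

(c) $\kappa_j:=\sup_{i>j}\limsup_k\mathbb E\|\pi^i-\pi^j\|_1$ *tends to zero as $j\to\infty$.*

(d) *For each $j$ and $\beta>0$ there is $\sigma_{j,\beta}$, not depending on $k$, such that*
$$\mathbb E\max_{s\in\mathcal S}|\langle s,\pi^j-\mathbb E_i\pi^j\rangle|\le\beta+\sigma_{j,\beta}(\delta+1/k)^{1/2}$$
*for all $i>j$ and every $\mathcal Y_0$-measurable family $\mathcal S$ of at most $e^{\delta k}$ functions from the edges to $[0,1]$.*

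PROOF. Shift the dyadic partitions of $\mathbb Z^d$ by a uniformly distributed element of $\mathcal X$, which is part of the auxiliary randomization. A *$j$-block* is the set of vertices, in both copies, located in one shifted cube of side $2^j$. It is *light* if its total count in $N^0$ is at most $M_j:=2^{dj^2}$, and *heavy* otherwise.

Let $I_j(x)$ be the largest light block of level between $1$ and $j$ that contains $x$, or the empty set if there is none. For fixed $j$, the nonempty sets $I_j(x)$ are equal or disjoint. Let $\mathcal F_{j,x}$ be generated by $\mathcal Y_j$ and the restriction of $\theta$ to $I_j(x)$. These $\sigma$-fields increase with $j$. Define
$$\pi^j_{xy}=\mathbb E[\pi_{xy}\mid\mathcal F_{j,x}].$$
Then (a) is immediate.

For (b), assume $2^j\le m$ and let $H$ be the union of the heavy $j$-blocks. We have $\mathbb E|H|\le2^{jd+2}\lambda_0k/M_j$. By (4) and the Cauchy–Schwarz inequality,
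$$\mathbb E\sum_{x\in H}|\mu_x-\mu_x^*|\le(2^{jd+3}/M_j)^{1/2}.\tag{5}$$
Put $\tilde\mu_x=\mathbb E[\mu_x\mid\mathcal F_{j,x}]$ for $x\in V$. Outside $H$ this equals $\mu_x$, so by (3), $\mathbb E\|\tilde\mu-\mu\|_1$ is at most twice the bound in (5). Conditional expectations given $\mathcal F_{j,x}$ and $\mathcal F_{j,y}$ agree on the $\mathcal Y_0$-measurable event $\{I_j(x)=I_j(y)\}$. Therefore
$$\mathbb E\|\partial\pi^j-\tilde\mu\|_1\le2\,\mathbb E\,\pi\{(x,y):I_j(x)\ne I_j(y)\}.$$

An edge in the last set is of one of two kinds. In the first, its ends lie in different $j$-blocks. By the random shift, such edges have expected mass at most $\sqrt d\,\Lambda^{1/p}2^{-j}$. In the second, one end lies both in $H$ and in a light block of lower level, and so has count at most $M_{j-1}$ in $N^0$. The expected $\mu$-mass of such vertices is at most $2^{jd+2}M_{j-1}/M_j$ plus the bound in (5). All these bounds tend to zero with $j$, which proves (b).

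For (c), put $a_x=(N_x^0+1)/k$ for $x\in\mathcal X^+$, and
$$\Psi_j=\mathbb E\sum_{x,y}(\pi^j_{xy})^2/a_x .$$
A Poisson variable $N$ with mean $t$ satisfies $\mathbb E(N+1)^{-1}\le1/t$. Hence $\Psi_j\le\mathbb E\sum_x\mu_x^2/a_x\le1/\lambda_0$, and also $\mathbb E\sum_xa_x\le2$. Martingale increments are orthogonal, so $\Psi_j$ is nondecreasing. Treating the edges longer than $r$ separately, we get for $i>j$
$$\mathbb E\|\pi^i-\pi^j\|_1\le\{2(2r+1)^d(\Psi_i-\Psi_j)\}^{1/2}+2\Lambda r^{-p}.$$
Take a subsequence along which every $\Psi_j$ converges. The limits form a bounded monotone sequence, and (c) follows by letting $j$ and then $r$ tend to infinity.

We turn to (d). The rows of $\pi^j$ for which $I_j(x)$ is empty are $\mathcal Y_j$-measurable. The other rows are grouped into at most $k$ disjoint blocks $I$. Those of block $I$ form a vector $\psi_I(\theta|_I)$, where the function $\psi_I$ is $\mathcal Y_j$-measurable and may be taken to satisfy $\|\psi_I(a)\|_1\le\|a\|_1/k$.

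Replace $\psi_I(a)$ by zero when $\|a\|_1\ge M$. As the blocks are light, the expected total change in $\ell_1$ norm is at most
$$2j\,\mathbb P\{\mathrm{Poisson}(\lambda_0M)\le M_j\},$$
which is below $\beta/4$ for large $M$. The truncated functions depend only on $\theta\wedge M$ and have norm at most $M/k$.

Apply Lemma 2 to them, using the batch $N^{j+1}$. This gives a $\mathcal Y_{j+1}$-measurable estimator $\pi^*$ of $\pi^j$. Given $(\theta,\mathcal Y_j)$, it is a constant plus at most $k$ independent terms of norm at most $\sigma/k$. Its conditional mean is within $\beta/2$ of $\pi^j$ in expected $\ell_1$ norm. Hoeffding's maximal inequality yields
$$\mathbb E\max_{s\in\mathcal S}|\langle s,\pi^j-\pi^*\rangle|\le\beta/2+\sigma\{2(\delta+k^{-1}\log2)\}^{1/2},$$
and (3) completes the proof. □

3.2. *Proof of Proposition* 1. The optimal dual potential is not bounded uniformly in $k$, so the approximate feasibility of Lemma 3(b) cannot be used against it directly. We shall subtract from it the potential of a second population, chosen from a short list.

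Fix $\eta\in(0,1)$, and fix $\gamma>0$ such that $q:=p(1+\gamma)<d/2$. Constants $C$ may depend on $d,p,\gamma,\lambda,\Lambda,\eta$ only. Define the 1-Lipschitz function
$$D(x)=\min\{|x-x_0|+|x_0-y_0|:\pi_{x_0y_0}>0\},$$
which we regard as a function on $V$. Lemma A.1 provides a function $\varphi$ on $V$, depending on $\theta$, with the following properties. With $S(e)=c(e)-\varphi[e]$ and $e=(x,y)$,
$$\langle\varphi,\mu\rangle\ge(1-\eta)T,\qquad0\le S(e)\le C(|e|+D(x))^p.\tag{6}$$
For $x,z$ in the same copy,
$$|\varphi(x)-\varphi(z)|\le C|x-z|\,(|x-z|+D(x))^{p-1}.\tag{7}$$
In particular, if $l\ge1$ and $|x-z|\le2\sqrt d\,l$, then
$$|\varphi(x)-\varphi(z)|\le\begin{cases}Cl^q,&D(x)\le l^{1+\gamma},\\ Cl^{-\gamma}D(x)^p,&D(x)>l^{1+\gamma}.\end{cases}\tag{8}$$
All dyadic cubes in this subsection are unshifted.

*Step* 1: *a second population.* Let $L\le m$ be a power of $2$. Call a dyadic cube of side $L$ *good* if $D\le L^{1+\gamma}$ at one of its points, and let $G$ be the set of vertices located in good cubes. Order all the cubes of side $L$ so that consecutive ones are adjacent. By adding a constant to $\varphi$ on $\mathcal X^+$ and subtracting it on $\mathcal X^-$, we make $\varphi|_{\mathcal X^+}$ vanish at the lowest corner of the first good cube, if there is one.

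The *label* $Z(\theta)$ consists of $G$ and of the integer parts of $L^{-q}\varphi|_{\mathcal X^+}$ at the lowest corners of the good cubes. If two successive good cubes are $r$ places apart, (7) leaves at most $Cr^p\le e^{C'r}$ possibilities for the difference of their integers. Hence there are at most $\exp(Ck/L^d)$ labels.

For each label $z$ of positive posterior probability, use the auxiliary randomization to draw $\theta^{(z)}$ from the conditional law of $\theta$ given $N^0$ and $Z(\theta)=z$. The list $(\theta^{(z)})$ is $\mathcal Y_0$-measurable. Put $\theta'=\theta^{(Z(\theta))}$, and mark the objects attached to $\theta'$ by primes. Then $(\theta',N^0)$ has the same law as $(\theta,N^0)$, and $\theta'$ has the same label as $\theta$.

On a good cube, $\varphi|_{\mathcal X^+}$ oscillates by at most $CL^q$, by (8). By (6), the values of $\varphi$ at the two copies of a point of such a cube have a sum of modulus at most $CL^q$. The same holds for $\varphi'$. Consequently
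$$u:=(\varphi-\varphi')\mathbf 1_G\quad\text{satisfies}\quad|u|\le A:=C_0L^q\tag{9}$$
for a constant $C_0$.

*Step* 2: *tail bounds.* Let $i>j\ge1$ and put $\bar\pi=\mathbb E_i\pi$, $\bar\mu=\partial\bar\pi$ and $\bar T=\mathbb E_iT=\langle c,\bar\pi\rangle$. For dyadic $l\le m$, an *$l$-cell* is a dyadic cube of side $l$ in one of the two copies. Let $|\nu|_l$ be the sum of $|\nu(I)|$ over the $2k/l^d$ cells $I$. The Cauchy–Schwarz inequality gives $\mathbb E|\mu-\mu^*|_l\le Cl^{-d/2}$. By (3) and the equality in law of Step 1,
$$\mathbb E|\mu-\bar\mu|_l+\mathbb E|\mu-\mu'|_l\le Cl^{-d/2}.\tag{10}$$

We claim that, for all $t>0$, each of $\mathbb E\mu\{D>t\}$, $\mathbb E\bar\mu\{D>t\}$ and $\mathbb E\mu\{D'>t\}$ is at most
$$\Gamma_k(t):=2\,\mathbb E\,\pi\{|e|>t/4\}+C_1t^{-d/2}.\tag{11}$$
For a suitable constant $C_1$, this is trivial unless $2\sqrt d\le t<2\sqrt d\,m$. In that range, let $l$ be the largest power of $2$ not exceeding $t/(2\sqrt d)$. The $l$-cells that meet $\{D>t\}$ lie in $\{D>t/2\}$. At both ends of an edge charged by $\pi$ we have $D\le2|e|$, so $\mu\{D>t/2\}\le2\pi\{|e|>t/4\}$. The same statements hold with primes, and (10) gives the claim.

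Since $T\le\Lambda$ and $d>2p$, we have $\int_1^\infty t^{p-1}\Gamma_k(t)\,dt\le C$. Hence
$$\mathbb E\langle D^p,\mu+\bar\mu\rangle\le C.\tag{12}$$
By Helly's theorem we may assume that $\mathbb E\pi\{|e|>t\}$ converges for every $t$, along a subsequence that does not depend on $\eta$, $L$, $i$ or $j$. The limit $\Gamma$ of $\Gamma_k$ is nonincreasing. Fatou's lemma then gives
$$\int_1^\infty t^{p-1}\Gamma(t)\,dt<\infty,\qquad\text{and so}\qquad\lim_{t\to\infty}t^p\,\Gamma(t)=0.\tag{13}$$

*Step* 3: *the unbounded part of the potential.* We show that
$$\mathbb E|\langle\varphi-u,\mu-\bar\mu\rangle|\le C(L^{q-d/2}+L^{-\gamma}).\tag{14}$$
For a function $g$ on $V$, let $g_l$ be constant on each $l$-cell and equal to $g$ at its lowest corner. We have
$$\varphi-u=\varphi_L-u_L+(\varphi-\varphi_L)\mathbf 1_{G^c}+(\varphi'-\varphi'_L)\mathbf 1_G,$$
and we treat the four terms in turn.

The function $\varphi_m$ is constant on each copy, so it is orthogonal to $\mu-\bar\mu$. Telescoping over dyadic $l$ and using (8), we obtain
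$$|\langle\varphi_L,\mu-\bar\mu\rangle|\le C\sum_{L\le l<m}\big(l^q|\mu-\bar\mu|_l+l^{-\gamma}\langle D^p,\mu+\bar\mu\rangle\big).$$
By (10) and (12), its mean obeys the bound in (14). The second term contributes at most $A|\mu-\bar\mu|_L$. The third contributes at most $CL^{-\gamma}\langle D^p,\mu+\bar\mu\rangle$, by the second case of (8). Both obey the same bound in mean.

The fourth term is $CL^q$ times a member of a $\mathcal Y_0$-measurable family $\mathcal S$ of at most $\exp(Ck/L^d)$ functions bounded by one. For such a function $s$ and $|t|\le1$,
$$\log\mathbb E\big[\exp(t\langle s,N^1-\lambda_1\theta\rangle)\mid\theta,\mathcal Y_0\big]\le2\lambda_1kt^2.$$
The maximal inequality with $t=L^{-d/2}$ gives
$$\mathbb E\max_{s\in\mathcal S}|\langle s,\mu-N^1/(\lambda_1k)\rangle|\le CL^{-d/2}.$$
An application of (3) finishes the proof of (14).

*Step* 4: *comparison with a local plan.* By (6),
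$$\begin{aligned}(1-\eta)T-\bar T&\le\langle\varphi,\mu\rangle-\langle c,\bar\pi\rangle\\&=\langle\varphi-u,\mu-\bar\mu\rangle+\langle u,\mu-\partial\pi^i\rangle+\langle u[\cdot],\pi^i\rangle-\langle S+u[\cdot],\bar\pi\rangle.\end{aligned}\tag{15}$$
The first term on the right is controlled by (14). The second is at most $A\|\mu-\partial\pi^i\|_1$.

Let $1\le B\le2A$. If both ends of $e$ are in $G$, then $u[e]=S'(e)-S(e)$. Thus $u[e]\le S'(e)\wedge2A$ and $S(e)+u[e]\ge S'(e)\wedge B$. On the other edges we use only $|u[e]|\le2A$ and $S\ge0$. The last two terms of (15) are therefore together at most
$$\langle S'\wedge B,\pi^i-\bar\pi\rangle+\int_B^{2A}\pi^i\{S'>t\}\,dt+4A(\partial\pi^i+\bar\mu)(G^c).\tag{16}$$

By Lemma 3(a),
$$\pi^i-\bar\pi=(\pi^i-\pi^j)+(\pi^j-\mathbb E_i\pi^j)+\mathbb E_i(\pi^j-\pi^i).$$
The function $(S'\wedge B)/B$ belongs to a $\mathcal Y_0$-measurable family indexed by the labels. By Lemma 3(c) and (d), the mean absolute value of the first term of (16) has upper limit at most
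$$B(2\kappa_j+\beta+C\sigma_{j,\beta}L^{-d/2}).$$

By (6), there is a constant $c_0>0$ such that $S'(e)>t$ implies $|e|>c_0t^{1/p}$ or $D'(x)>c_0t^{1/p}$. Since $\mathbb E\pi^i=\mathbb E\pi$, Step 2 gives
$$\mathbb E\,\pi^i\{S'>t\}\le2\Gamma_k(c_0t^{1/p})+\mathbb E\|\partial\pi^i-\mu\|_1.$$
Finally, $G^c\subseteq\{D>L^{1+\gamma}\}$, so Step 2 also bounds the last term of (16). Collecting these estimates, and using bounded convergence on $[B,2A]$, we find
$$\begin{aligned}\limsup_k\mathbb E(T-\bar T)_+\le{}&\eta\Lambda+2\int_B^\infty\Gamma(c_0t^{1/p})\,dt+B(2\kappa_j+\beta)\\&+C\big\{B\sigma_{j,\beta}L^{-d/2}+L^{q-d/2}+L^{-\gamma}+L^q\,\Gamma(L^{1+\gamma})\big\}+7A\tau_i .\end{aligned}$$

We now choose the parameters in order. By (13), we can take $B$ so that the integral term is at most $\eta$. Next we take $j$ and $\beta$ so that $B(2\kappa_j+\beta)\le\eta$. As $L^q=(L^{1+\gamma})^p$, (13) lets us take $L$ so large that $2A\ge B$ and the term with braces is at most $\eta$. Last, we take $i>j$ so that $7A\tau_i\le\eta$.

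By (2), the upper limit of the Bayes risk is at most $2(\Lambda+4)\eta$. Since $\eta$ is arbitrary, the proposition follows. □

3.3. *Proof of Theorem* 1. Write $\varepsilon_n=n^{-1/d}$ and $W=W_p(P,Q)$. Here constants $C$ depend on $d$ and $p$ only.

For (a), fix $\lambda\in(0,1]$ and let $m$ be the largest power of $2$ such that $2\lambda m^d\le n$. Let $\theta$ record the counts, in the cubes of side $1/m$, of $k=m^d$ observations from each of $P$ and $Q$. By (1) and the triangle inequality,
$$\mathbb E\big|T(\theta)^{1/p}/m-W\big|\le C/m\le C\lambda^{1/d}\varepsilon_n.$$
If $W\le\Lambda_0\varepsilon_n$, then $\mathbb ET(\theta)^{1/p}$ is bounded uniformly in $n$, $P$ and $Q$. We may therefore fix $\Lambda$ such that $\mathbb P\{T(\theta)>\Lambda\}\le\lambda/\Lambda_0$.

Generate a batch as in Lemma 1, and let $\widehat T\ge0$ be the estimator given by Proposition 1. Put $\widehat W=\min(\widehat T^{1/p}/m,\Lambda_0\varepsilon_n)$, or $\widehat W=0$ if the observations run out. Since $|a^{1/p}-b^{1/p}|\le|a-b|^{1/p}$,
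$$\mathbb E|\widehat W-W|\le\big(C\lambda^{1/d}+\lambda+o(1)\big)\varepsilon_n$$
uniformly over $\{W\le\Lambda_0\varepsilon_n\}$. As $\lambda$ is arbitrary, (a) follows.

For (b), let $\widetilde W$ be the plug-in estimator and fix $a\ge1$. Let $\widehat W\in[0,3a\varepsilon_n]$ be given by (a) with $\Lambda_0=3a$. We use $\widehat W$ if $\widetilde W\le2a\varepsilon_n$, and $\widetilde W$ otherwise. The error of this estimator is at most
$$|\widehat W-W|\mathbf 1(W\le3a\varepsilon_n)+|\widetilde W-W|\mathbf 1(W>a\varepsilon_n)+3|\widetilde W-W|\mathbf 1(|\widetilde W-W|>a\varepsilon_n).$$
The first term has mean $o(\varepsilon_n)$. By Lemma A.2, the second has mean at most $Ca^{1-(p\wedge2)}\varepsilon_n$. By (1), the third has mean at most $Ca^{1-p}\varepsilon_n$. Since $p>1$, letting $n$ and then $a$ tend to infinity proves (b). □

**4. Arbitrary costs on a finite set.** Let $n(k,\varepsilon)$ be the smallest $n$ with the following property: for every cost $c:\mathcal X^2\to[0,1]$ on $k$ points, some estimator satisfies $\mathbb E|\widehat T-T_c(P,Q)|\le\varepsilon$ for all $P$ and $Q$.

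THEOREM 2. *For every $\varepsilon>0$, we have $n(k,\varepsilon)=o(k)$ as $k\to\infty$.*

REMARK. The theorem covers the distance $W_1$ on every $k$-point metric space of diameter one.

Again we begin with populations. Let $M$ be a positive integer and let $w$ map the edges into $[0,1]$. Let the *capacity* $b_x\in[0,M]$ of each vertex be a known function of $\theta_x\wedge M$, and define
$$F(\theta)=k^{-1}\max\{\langle w,\pi\rangle:\pi\ge0,\ \partial\pi\le b\}.$$
Scaling down the edges at overloaded vertices shows that every plan $\xi$ satisfies
$$kF(\theta)\ge\langle w,\xi\rangle-\|(\partial\xi-b)_+\|_1.\tag{17}$$
In particular, $kF$ is 1-Lipschitz in $b$ for the $\ell_1$ norm.

PROPOSITION 2. *Fix $M$ and $\lambda\in(0,1]$. The minimax risk for estimating $F(\theta)$ from a batch of intensity $\lambda$ tends to zero as $k\to\infty$, uniformly in $w$ and in the capacity functions.*

PROOF. Fix a prior and a maximizer $\pi=\pi(\theta)$. Constants $C$ depend on $M$ only. No geometry is available, so the neighborhoods will be built from the posterior. We construct increasing $\mathcal Y_j$-measurable edge sets $H_j$ with degrees at most $\Delta_j$, starting from $H_1=\varnothing$, $\Delta_1=1$ and $\ell_0=0$. The numbers $\Delta_j,\ell_j,s_j,\sigma_j,\delta_j$ below depend only on $j$, $M$ and $\lambda$.

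*Step* 1: *a local plan on $H_j$.* Let $\mathcal F_x(r)$ be generated by $\mathcal Y_j$ and the values of $\theta\wedge M$ on the ball of radius $r$ about $x$ in the graph $H_j$. For $e=(x,y)$ put $\mathcal F_e(r)=\mathcal F_x(r)\vee\mathcal F_y(r)$. On the event $\{e\in H_j\}$, both $\mathcal F_x(r)$ and $\mathcal F_y(r)$ lie between $\mathcal F_e(r-1)$ and $\mathcal F_e(r)$.

Put $\ell_j=\ell_{j-1}+4j^2M^2\Delta_j$. Since $\|\pi\|_2^2\le M^2k$, orthogonality of martingale increments gives a nonrandom $r_j\in(\ell_{j-1},\ell_j]$ such that
$$\mathbb E\sum_{e\in H_j}\big(\mathbb E[\pi_e\mid\mathcal F_e(r_j)]-\mathbb E[\pi_e\mid\mathcal F_e(r_j-1)]\big)^2\le\frac{k}{4j^2\Delta_j}.$$
Write $\mathcal F_{j,x}=\mathcal F_x(r_j)$ and $\hat\pi_e=\mathbf 1(e\in H_j)\,\mathbb E[\pi_e\mid\mathcal F_e(r_j-1)]$. By the Cauchy–Schwarz inequality,
$$\mathbb E\sum_{x\in V}\ \sum_{e\ni x,\,e\in H_j}\big|\hat\pi_e-\mathbb E[\pi_e\mid\mathcal F_{j,x}]\big|\le k/j.$$

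Introduce two vectors in $[0,M]^V$,
$$a^j_x=\sum_{e\ni x,\,e\notin H_j}\pi_e,\qquad v^j_x=\sum_{e\ni x,\,e\in H_j}w_e\pi_e.$$
For $z=a$ or $z=v$, write $\hat z^j_x=\mathbb E[z_x^j\mid\mathcal F_{j,x}]$ and $\bar z^j=\mathbb E_jz^j$. As $b_x$ is $\mathcal F_{j,x}$-measurable, we obtain
$$\mathbb E\|(\partial\hat\pi+\hat a^j-b)_+\|_1\le k/j,\qquad\mathbb E\Big|\langle w,\hat\pi\rangle-\tfrac12\sum_x\hat v^j_x\Big|\le k/j.\tag{18}$$

*Step* 2: *the next graph.* Given $\mathcal Y_j$, the variable $\hat z^j_x$ is a function of $\theta\wedge M$ on a ball with at most $s_j:=(\Delta_j+1)^{\ell_j}$ vertices. Each ball meets at most $s_j^2$ of these balls. Lemma 2, applied to $N^{j+1}$, gives estimators of the $\hat z_x^j$ with bias at most $1/j$, bounded by some $\sigma_j\ge1$. Estimators attached to disjoint balls are independent given $(\theta,\mathcal Y_j)$. By (3), every $\mathcal Y_j$-measurable vector $\omega$ thus satisfies
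$$\mathbb E|\langle\omega,\hat z^j-\mathbb E_{j+1}\hat z^j\rangle|\le2\,\mathbb E\big(\|\omega\|_1/j+s_j\sigma_j\|\omega\|_2\big).\tag{19}$$
We set
$$\delta_j=(js_j\sigma_j)^{-2},\qquad H_{j+1}=H_j\cup\{e:\mathbb E_j\pi_e>\delta_j\},\qquad\Delta_{j+1}=\Delta_j+\lceil M/\delta_j\rceil.$$
This completes the recursion. The $\sigma$-fields $\mathcal F_{j,x}$ increase with $j$.

*Step* 3: *choice of a level.* Let $\Psi_j=\mathbb E(\|\hat z^j\|_2^2+\|\bar z^j\|_2^2)\le4M^2k$, and let $z'_x=\mathbb E[z^j_x\mid\mathcal F_{j+1,x}]$. Since $\|z^{j+1}-z^j\|_1\le2\pi(H_{j+1}\setminus H_j)$, orthogonality gives
$$\mathbb E\|z'-\hat z^j\|_2^2+\mathbb E\|\mathbb E_{j+1}z^j-\bar z^j\|_2^2\le\Psi_{j+1}-\Psi_j+8M\,\mathbb E\pi(H_{j+1}\setminus H_j).$$
The partial sums over $j$ of the right-hand side are at most $Ck$. Moreover,
$$\mathbb E_{j+1}\hat z^j-\bar z^j=\mathbb E_{j+1}(\hat z^j-z')+(\mathbb E_{j+1}z^j-\bar z^j).$$
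For any $J\ge1$ there is consequently a level $j\in[J,2J)$ at which, for both $z=a$ and $z=v$,
$$\mathbb E\pi(H_{j+1}\setminus H_j)\le Ck/J,\qquad\mathbb E\|\mathbb E_{j+1}\hat z^j-\bar z^j\|_1\le Ck/\sqrt J.\tag{20}$$

We fix this $j$, drop it from the superscripts and put $\epsilon=J^{-1/2}+s_j\sigma_jk^{-1/2}$. Let $\omega$ be a $\mathcal Y_j$-measurable vector with entries in $[0,1]$. Let $\Omega$ be a $\mathcal Y_j$-measurable matrix with entries in $[0,\delta_j]$ and with row and column sums at most $M$. Apply (19) to $\omega$ and to each row of $\Omega$, and use (20). This gives
$$\mathbb E|\langle\omega,\hat z-\bar z\rangle|\le Ck\epsilon,\qquad\mathbb E\|\Omega(\hat z-\bar z)\|_1\le Ck\epsilon.\tag{21}$$

*Step* 4: *the rarely used edges.* Fix $\eta\in(0,1)$. Let $\rho$ be the restriction of $\mathbb E_j\pi$ to the edges outside $H_{j+1}$ both of whose ends satisfy $\bar a_x\ge\eta$. We regard $\rho$ and $w$ also as symmetric matrices on $V$. Then $\rho_e\le\delta_j$ and $\partial\rho\le\bar a$. By (20),
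$$\mathbb E\Big|k\,\mathbb E_jF-\tfrac12\sum_x\bar v_x-\langle w,\rho\rangle\Big|\le2\eta k+Ck/J.\tag{22}$$
Put $\zeta_x=\hat a_x/\bar a_x$ if $\bar a_x\ge\eta$, and $\zeta_x=1$ otherwise, so that $\zeta_x\le M/\eta$. Consider the plan
$$\xi_{xy}=\hat\pi_{xy}+\rho_{xy}\zeta_x\zeta_y.$$

The marginal of its second part at a vertex $x$ is at most
$$\hat a_x+\frac M\eta\Big|\sum_y\rho_{xy}(\zeta_y-1)\Big|.$$
By (18), and by (21) with $\Omega_{xy}=\eta\rho_{xy}/\bar a_y$ (where $0/0=0$), we get $\mathbb E\|(\partial\xi-b)_+\|_1\le C\eta^{-2}k\epsilon$. Furthermore,
$$\langle w,\xi-\hat\pi-\rho\rangle=\sum_{x\in\mathcal X^+}\zeta_x\sum_yw_{xy}\rho_{xy}(\zeta_y-1)+\sum_{x\in\mathcal X^+}(\zeta_x-1)\sum_yw_{xy}\rho_{xy}.$$
The two inequalities in (21) bound the mean absolute value of this expression by $C\eta^{-2}k\epsilon$. Also, by (18) and (21), $\langle w,\hat\pi\rangle$ is within $Ck\epsilon$ of $\frac12\sum_x\bar v_x$ in mean. Together with (17) and (22), this yields
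$$\mathbb E(\mathbb E_jF-F)_+\le2\eta+C\eta^{-2}\Big(J^{-1/2}+k^{-1/2}\max_{i<2J}s_i\sigma_i\Big).$$
The right-hand side does not involve the prior, $w$ or the capacities. We apply (2) and let $k\to\infty$, then $J\to\infty$, then $\eta\to0$. □

PROOF OF THEOREM 2. Let $\varepsilon\le1/2$ and $\kappa\in(0,1)$, and put $n_0=\lceil\kappa k\rceil$. We first remove large atoms by the splitting device of Diakonikolas and Kane [5].

Take $n_0$ observations from $P$. Split each point seen $i$ times into $i+1$ equally likely points, which inherit its costs. Do the same for $Q$. The resulting measures $P'$ and $Q'$ have at most $2k$ atoms each and the same transport cost, and observations from them can be simulated. Since $\mathbb E(1+\mathrm{Bin}(n_0,t))^{-1}\le1/(n_0t)$, we have $\mathbb E\|P'\|_2^2\le1/n_0$, and likewise for $Q'$.

Add null atoms so that each side has $K=\lceil k/\varepsilon^2\rceil$ points. Let $\theta$ be a population of $K$ observations from each of $P'$ and $Q'$. Then
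$$\mathbb E\|\theta/K-(P',Q')\|_1\le4\varepsilon,\qquad\frac{\mathbb E\|(\theta-M)_+\|_1}K\le\frac{\mathbb E\|\theta\|_2^2}{MK}\le\frac{2(1+K/n_0)}M.$$
Choose $M$, depending only on $\kappa$ and $\varepsilon$, so that the last bound is at most $\varepsilon$.

Take $w=1-c$ and $b=\theta\wedge M$. A plan whose marginals are dominated by $(P',Q')$ can be completed to a coupling. The maximum of $\langle w,\pi\rangle$ over such plans is therefore $1-T_c(P,Q)$. The Lipschitz property then gives $\mathbb E|1-F(\theta)-T_c(P,Q)|\le5\varepsilon$.

By Lemma 1 and Proposition 2 with $\lambda=\kappa\varepsilon^2/4$, we can estimate $F(\theta)$ with risk $o(1)$ from $n_0$ further observations on each side. Thus $n(k,6\varepsilon)\le2\lceil\kappa k\rceil$ for large $k$, and $\kappa$ is arbitrary. □

**5. Monotone distributions on a partially ordered set.** Let $\preceq$ be a known partial order on a set of $k$ points. A function $f$ is *monotone* if $x\preceq y$ implies $f(x)\le f(y)$. Let $\mathrm{dist}(P)$ be the $\ell_1$ distance from $P$ to the cone of nonnegative monotone functions. By normalization, the $\ell_1$ distance from $P$ to the monotone probability distributions lies between $\mathrm{dist}(P)$ and $2\,\mathrm{dist}(P)$.

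COROLLARY 1. *For every $\varepsilon>0$, $\mathrm{dist}(P)$ can be estimated with mean absolute error at most $\varepsilon$ from $o(k)$ observations, uniformly over $P$ and over all partial orders. Consequently, $o(k)$ observations suffice to distinguish, with error probability at most $1/3$, monotone distributions from those at $\ell_1$ distance at least $\varepsilon$ from every monotone distribution.*

PROOF. Add incomparable null points to reach $K=\lceil k/\varepsilon^2\rceil$ points, and let $\theta$ be the counts of $K$ observations. The functional $\mathrm{dist}$ is homogeneous and 1-Lipschitz, so $\mathbb E|\mathrm{dist}(\theta)/K-\mathrm{dist}(P)|\le\varepsilon$.

For an integer $t\ge0$, let $\nu_t$ be the Hamming distance from $\{\theta>t\}$ to the nearest upward closed set. Then $\mathrm{dist}(\theta)=\sum_t\nu_t$. One inequality follows by summing the indicators of the nearest sets, and the other by integrating over the level sets of a monotone function. Hence
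$$\mathrm{dist}(\theta)=\sum_{t<M}\nu_t+\mathrm{dist}\big((\theta-M)_+\big).$$

Fix $\lambda\in(0,1]$ and let $N$ be a batch of intensity $\lambda$. The vectors $(\theta-M)_+$ and $(N/\lambda-M)_+$ vanish outside a set of expected size at most $2K/M$. By the Cauchy–Schwarz inequality, their expected $\ell_1$ distance is at most $K\{2/(\lambda M)\}^{1/2}$. For a suitable fixed $M$, the last term is thus estimated with mean error at most $\varepsilon K$.

Next, $\nu_t$ is the size of a smallest vertex cover of the bipartite graph $\{(x,y):x\preceq y,\ \theta_x>t\ge\theta_y\}$. By König's theorem it is also the size of a largest matching in that graph; see [8]. Thus $\nu_t/K$ is a functional of the form $F$. Both copies carry $\theta$, the weights are $w_{xy}=\mathbf 1(x\preceq y)$, and the capacities are $\mathbf 1(\theta_x>t)$ on $\mathcal X^+$ and $\mathbf 1(\theta_y\le t)$ on $\mathcal X^-$.

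Proposition 2 estimates these $M$ functionals with risk $o(1)$ from two batches. As in Lemma 1, these batches require at most $4\lambda K$ observations, outside an event of vanishing probability. The total risk is at most $2\varepsilon+o(1)$, and $\lambda$ and $\varepsilon$ are arbitrary. The test follows by Markov's inequality. □

**6. Open problems.** The results above decide whether the plug-in orders $n^{-1/d}$ and $k$ can be improved. They do not say by how much.

6.1. *Exact rates.* The proofs choose a level by a pigeonhole argument, and the variance in Lemma 2 grows rapidly from one level to the next. Any explicit gain extracted from them would be far smaller than logarithmic. We do not determine the exact order of $R_n$ or of $n(k,\varepsilon)$. For $p=1$ we make no claim beyond Theorem 1(a).

6.2. *Computation.* Our estimators are obtained from the minimax theorem. It would be useful to have estimators with the same properties that can be computed in polynomial time.

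## APPENDIX

**Two facts about optimal transport.** The first lemma is a standard regularization by sup-convolution. We use the notation of Section 3.2.

LEMMA A.1. *For each $\eta\in(0,1)$ there is a function $\varphi$ satisfying* (6) *and* (7), *with $C$ depending only on $p$ and $\eta$.*

PROOF. By linear programming duality, there are $f_0,g_0$ with $f_0(x)+g_0(y)\le|x-y|^p$ everywhere and with equality on the support of $\pi$. Choose $K\ge2^p$ such that
$$(r+s+t)^p\le(1-\eta)^{-1}s^p+K(r^p+t^p)\qquad\text{for all }r,s,t\ge0.$$
Put $f(x)=\max_{x_1}\{f_0(x_1)-K|x-x_1|^p\}$, and define $g$ from $g_0$ in the same way. Let $\varphi$ equal $(1-\eta)f$ on $\mathcal X^+$ and $(1-\eta)g$ on $\mathcal X^-$. The choice of $K$ gives $S\ge0$. Since $f\ge f_0$ and $g\ge g_0$, we also have $\langle\varphi,\mu\rangle\ge(1-\eta)T$.

Let $(x_0,y_0)$ attain $D(x)$. Both points are within distance $D(x)$ of $x$. Using them in the two maxima gives $f(x)+g(y)\ge-2K(|x-y|+D(x))^p$, which completes (6).

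If $x_1$ attains $f(x)$, then
$$K|x-x_1|^p-KD(x)^p\le f_0(x_1)-f_0(x_0)\le|x_1-y_0|^p\le\tfrac K2\big(|x-x_1|^p+D(x)^p\big).$$
Thus $|x-x_1|\le3D(x)$, and
$$f(x)-f(z)\le K\big(|z-x_1|^p-|x-x_1|^p\big)\le Kp\,|x-z|\,(|x-z|+3D(x))^{p-1}.$$
Exchanging $x$ and $z$, and using that $D$ is 1-Lipschitz, proves (7) on $\mathcal X^+$. The argument for $g$ is the same. □

Bounds of the following type appear in [4, 10, 12, 14]. We include a short proof of the form used above.

LEMMA A.2. *Let $p>1$, $d>2p$ and $\alpha=p\wedge2$. In the notation of Section* 3.3, *if $W\ge\varepsilon_n$, then*
$$\mathbb E|\widetilde W-W|\le C\varepsilon_n(\varepsilon_n/W)^{\alpha-1}.$$

PROOF. Draw two independent samples of size $n$ from an optimal coupling of $P$ and $Q$. Match them so as to minimize the mean $p$th power of the distance between midpoints. For matched pairs $(X,Y)$ and $(X',Y')$, put
$$v=\tfrac12(Y-X+Y'-X'),\qquad z=\tfrac12(X'+Y'-X-Y).$$
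Then $Y'-X=v+z$ and $Y-X'=v-z$. Averaged over the matching, $|z|^p$ has mean at most $C\varepsilon_n^p$ by (1), and $|v|^p$ has mean at most $W^p$ by convexity. Moreover,
$$|v+z|^p+|v-z|^p\le2|v|^p+C\big(|v|^{p-\alpha}|z|^\alpha+|z|^p\big),$$
by Taylor's formula if $|z|\le|v|/2$ and trivially otherwise.

The $X$'s and the $Y'$'s are independent samples from $P$ and $Q$, and so are the $X'$'s and the $Y$'s. Hölder's inequality therefore gives
$$\mathbb E\widetilde W^p\le W^p+CW^{p-\alpha}\varepsilon_n^\alpha.$$

In the other direction, $(P,Q)$ has optimal dual potentials bounded by a constant. Integrating them against $(P_n,Q_n)$ shows that $\mathbb E(W^p-\widetilde W^p)_+\le Cn^{-1/2}\le C\varepsilon_n^p$. Hence $\mathbb E|\widetilde W^p-W^p|\le CW^{p-\alpha}\varepsilon_n^\alpha$. The lemma follows from $|\widetilde W-W|\le|\widetilde W^p-W^p|/W^{p-1}$. □

## REFERENCES

[1] Aliakbarpour, M., Gouleakis, T., Peebles, J., Rubinfeld, R. and Yodpinyanee, A. (2019). Towards testing monotonicity of distributions over general posets. In *Proc. COLT*.

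[2] Behnezhad, S., Derakhshan, M. and Hajiaghayi, M. (2020). Stochastic matching with few queries: $(1-\varepsilon)$ approximation. In *Proc. STOC*.

[3] Bhattacharyya, A., Fischer, E., Rubinfeld, R. and Valiant, P. (2011). Testing monotonicity of distributions over general partial orders. In *Proc. Innovations in Computer Science*.

[4] Chizat, L., Roussillon, P., Léger, F., Vialard, F.-X. and Peyré, G. (2020). Faster Wasserstein distance estimation with the Sinkhorn divergence. In *Proc. NeurIPS*.

[5] Diakonikolas, I. and Kane, D. M. (2016). A new approach for testing properties of discrete distributions. In *Proc. FOCS*.

[6] Do Ba, K., Nguyen, H. L., Nguyen, H. N. and Rubinfeld, R. (2011). Sublinear time algorithms for earth mover's distance. *Theory Comput. Syst.* **48**.

[7] Ferguson, T. S. (1967). *Mathematical Statistics: A Decision Theoretic Approach*. Academic Press.

[8] Fischer, E., Lehman, E., Newman, I., Raskhodnikova, S., Rubinfeld, R. and Samorodnitsky, A. (2002). Monotonicity testing over general poset domains. In *Proc. STOC*.

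[9] Fournier, N. and Guillin, A. (2015). On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields* **162**.

[10] Hundrieser, S., Staudt, T. and Munk, A. (2022). Empirical optimal transport between different measures adapts to lower complexity. arXiv:2202.10434.

[11] Jiao, J., Han, Y. and Weissman, T. (2018). Minimax estimation of the $L_1$ distance. *IEEE Trans. Inform. Theory* **64**.

[12] Kato, K. and Wang, B. (2026). Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713.

[13] Liang, T. (2019). On the minimax optimality of estimating the Wasserstein metric. arXiv:1908.10324.

[14] Manole, T. and Niles-Weed, J. (2024). Sharp convergence rates for empirical optimal transport with smooth costs. *Ann. Appl. Probab.* **34**.

[15] Montanari, A. (2008). Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* **19**.

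[16] Niles-Weed, J. and Rigollet, P. (2022). Estimation of Wasserstein distances in the spiked transport model. *Bernoulli* **28** 2663–2688.

[17] Roueff, F. and Rydén, T. (2005). Nonparametric estimation of mixing densities for discrete distributions. *Ann. Statist.* **33**.

[18] Tao, T. (2006). Szemerédi's regularity lemma revisited. *Contrib. Discrete Math.* **1**.

[19] Valiant, G. and Valiant, P. (2011). The power of linear estimators. In *Proc. FOCS*.
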